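\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Sk}{Sk}

\begin{document}

\title[Weinstein decompositions in every dimension]{Symplectic manifolds of every dimension admit Weinstein decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed symplectic $2n$--manifold with rational symplectic class can be cut into $n+1$ pieces, each of which is a Weinstein $1$--handlebody for the restriction of the symplectic form. The number of pieces is optimal, and one of them can be taken to be a ball. The case $n=2$ yields the Weinstein trisections of Lambert-Cole, Meier and Starkston.
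\end{abstract}

\maketitle

\section{Introduction}

A Heegaard splitting cuts a $3$--manifold into two $1$--handlebodies, and a trisection cuts a $4$--manifold into three \cite{GK}. Rubinstein and Tillmann showed that the pattern continues: a closed PL manifold of dimension $2n$ is a union of $n+1$ $1$--handlebodies with disjoint interiors \cite{RT}. Smooth multisections of a different kind, with more pieces, also exist in all dimensions \cite{BCGM,CMRZ}. Since an oriented $1$--handlebody of even dimension carries a Weinstein structure, one can ask whether a symplectic manifold can be cut up so that its own symplectic form makes every piece Weinstein.

The model is the toric decomposition of $\CP^n$ into $n+1$ balls. In dimension four this model led Lambert-Cole and Meier to define Weinstein trisections \cite{LM}, and Lambert-Cole, Meier and Starkston proved that they exist \cite{LMS}. Later work gave a converse construction \cite{LC}, examples on products of surfaces \cite{Ogawa}, and a version for Weinstein domains \cite{IS}. All of these results are four-dimensional, and we know of no general existence theorem in any higher dimension. The proof in \cite{LMS} uses branched coverings of $\CP^2$, bridge position for surfaces, and the classification of fillings of $\#^k(S^1\times S^2)$.

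Our main result removes the restriction on the dimension.

\begin{theorem}\label{thm:main}
Let $(X,\omega)$ be a closed, connected symplectic manifold of dimension $2n\geq2$ such that $[\omega]$ is rational. Then $X=Z_0\cup\dots\cup Z_n$, where the $Z_j$ are compact, connected, codimension zero submanifolds with corners, their interiors are disjoint, and each $(Z_j,\omega|_{Z_j})$ is a Weinstein domain with only $0$-- and $1$--handles. Moreover, $Z_0$ is a ball.
\end{theorem}

Fewer than $n+1$ pieces never suffice, and on the torus $T^{2n}$ no second piece can be a ball (Proposition~\ref{prop:sharp}). When $n=2$ the decomposition becomes a Weinstein trisection after $1$--handles are added (Remark~\ref{rmk:trisection}). The theorem of \cite{LMS} is stated without a rationality hypothesis, but the branched coverings in its proof satisfy $[f^*\omega_{FS}]=k[\omega]$, and it is quoted for rational forms in \cite{LC}. We do not remove this hypothesis.

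The proof is an induction on $n$ and does not use the four-dimensional theorem. By work of Donaldson \cite{Donaldson}, Biran \cite{Biran} and Giroux \cite{Giroux}, $X$ is the union of a Weinstein domain and a disk bundle over a symplectic divisor $D$. A decomposition of $D$ cuts the disk bundle into $n$ pieces. Only one new piece is allowed, while the Weinstein domain can have handles of every index up to $n$. We keep its $0$--handle as the new piece, and we absorb the handles of index $2j+1$ and $2j+2$ into the piece lying over the $j$th piece of $D$. For this to work, the pieces of $D$ must be thin enough for general position arguments. The induction therefore proves the following as well.

\begin{theorem}\label{thm:thin-intro}
For $(X,\omega)$ as in Theorem~\ref{thm:main}, there are compact sets $K^0\subset K^2\subset\dots\subset K^{2n}=X$, with $K^{2j}$ a finite union of submanifolds of dimension at most $2j$, having the following property. Given neighborhoods $O_j$ of $K^{2j}$, the decomposition can be chosen so that $Z_0\cup\dots\cup Z_j\subset O_j$ for all $j$.
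\end{theorem}

Several ingredients come from earlier work. Cells of consecutive dimensions are paired in \cite{RT}, and Biran's decomposition is iterated in \cite{Opshtein}. We replace critical points by disks of zeros, following Starkston \cite{Starkston}; see also \cite{AEN}. Perturbing a Liouville field off an invariant hypersurface by a homogeneous Hamiltonian is an idea from the theory of Liouville sectors \cite{GPS}.

Section~\ref{sec:defs} contains the definitions, and Section~\ref{sec:thin} sets up the induction. We prepare the complement of the divisor in Section~\ref{sec:position}, construct the pieces in Section~\ref{sec:split}, and make them thin in Section~\ref{sec:compress}. Examples appear in Section~\ref{sec:examples}.

\section{Definitions, sharpness, and open questions}\label{sec:defs}

The Liouville field $V$ of a primitive $\lambda$ of $\omega$ is defined by $\iota_V\omega=\lambda$, and the Hamiltonian field $H_f$ by $\iota_{H_f}\omega=df$. Thus $\lambda+df$ has Liouville field $V+H_f$. We say that a vector field $V$ \emph{exits} a set $\{h_1\leq0,\dots,h_m\leq0\}$ if $Vh_i>0$ at every point of the set where $h_i=0$. The index of a hyperbolic zero is the dimension of its stable manifold.

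\begin{definition}\label{def:WD}
Let $G_1,\dots,G_n$ be smooth functions on a closed symplectic manifold $(X^{2n},\omega)$. Put $G_0=1$ and
\[
X_j=\{G_l\leq0\text{ for all }l>j\},\qquad Z_j=X_j\cap\{G_j\geq0\}.
\]
The \emph{sectors} $Z_0,\dots,Z_n$ form a \emph{Weinstein decomposition} if near each $Z_j$ there is a primitive $\lambda_j$ of $\omega$ whose Liouville field $V_j$ satisfies the following.
\begin{enumerate}
\item $V_j$ exits $Z_j$.
\item On $Z_j$, the field $V_j$ is gradient-like for a Morse function. Its zeros are hyperbolic of index at most $1$, and of index $0$ if $j=0$.
\end{enumerate}
\end{definition}

Write $\Inv(V,N)$ for the union of the complete orbits of $V$ that are contained in $N$. A $C^1$--small change of the $G_j$ preserves (1) and does not change $\Inv(V_j,Z_j)$. It therefore preserves (2) and the connectedness of the sectors. So we can put the zero sets of the $G_j$ in general position. The sectors are then manifolds with corners, they have disjoint interiors, and $X_j=Z_0\cup\dots\cup Z_j$. Rounding corners turns each sector into a Weinstein domain in the usual sense. For $n\geq2$, a connected sector is thus a copy of $\natural^k(S^1\times B^{2n-1})$.

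During the construction we allow $G_j$ to be \emph{piecewise smooth}, that is, locally built from finitely many smooth functions by maxima and minima. An inequality for $VG_j$ at a point is then required of every smooth branch that is in effect arbitrarily near that point. Such strict inequalities survive when $G_j$ is mollified. Only the sign of $G_j$ near $X_j$ and its germ along its zero set there will matter.

We will use two standard facts from dynamics.

\begin{lemma}\label{lem:dynamics}
Let $V$ be a vector field defined near a compact set $N$.
\begin{enumerate}
\item Any neighborhood of $\Inv(V,N)$ contains $\Inv(V',N)$ for all $V'$ sufficiently close to $V$.
\item Suppose that $V$ exits $N$, that its zeros are hyperbolic, and that every complete orbit in $N$ tends to a zero in both directions. If the nonconstant orbits form no oriented cycle, then $V$ is gradient-like for a Morse function.
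\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from compactness. In (2) the zeros form a Morse decomposition, so there is a smooth function that increases strictly along $V$ away from the zeros \cite{Conley,WY}. Add a small multiple of a cut-off quadratic Lyapunov function at each zero. The derivative of the sum along $V$ is bounded below by a positive quadratic form near each zero, so the sum is Morse.
\end{proof}

\begin{proposition}\label{prop:sharp}
A closed symplectic $2n$--manifold is not a union of fewer than $n+1$ Liouville domains. In a Weinstein decomposition of $T^{2n}$, at most one sector is a ball.
\end{proposition}

\begin{proof}
If cohomology classes $a_1,\dots,a_m$ vanish respectively on the members of an open cover, then $a_1\cdots a_m=0$. The first claim follows because $[\omega]^n\neq0$. A class of degree two vanishes on a $1$--handlebody, and a class of degree one vanishes on a ball. If two sectors were balls, every product of $2(n-1)+2=2n$ classes of degree one would vanish. This is false on $T^{2n}$.
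\end{proof}

\begin{remark}\label{rmk:trisection}
Let $n=2$ and let the sectors be connected. Their boundaries are connected, so $\Sigma=Z_0\cap Z_1\cap Z_2$ is nonempty and no component of a double intersection is closed. The proof of \cite[Proposition 2.8]{LMS} transfers a neighborhood of a properly embedded arc in a double intersection to the third sector as a Weinstein $1$--handle, and keeps the other two sectors Weinstein. The arc is assumed there to be boundary-parallel, but only in order to control the topology. By drilling out enough arcs we make one double intersection a union of handlebodies. This adds $1$--handles to the other two, so we can treat all three in turn. Then $\Sigma$ is connected because $\partial Z_0$ is, and we have a Weinstein trisection.
\end{remark}

Since $H^2(Z_j;\R)=0$, a symplectic form close to $\omega$ has primitives close to the $\lambda_j$. Hence the forms that admit a Weinstein decomposition make up an open set, and Theorem~\ref{thm:main} shows that this set is dense.

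\begin{question}
Does every symplectic form on a closed manifold admit a Weinstein decomposition?
\end{question}

Rubinstein and Tillmann also require the intersections of the sectors to have spines of small dimension. We make no such claim for $n\geq3$.

\begin{question}
Can a Weinstein decomposition always be chosen to be a multisection in the sense of \cite{RT}?
\end{question}

\section{Thin stratifications and Donaldson divisors}\label{sec:thin}

In this section we formulate the statement that will be proved by induction, and we describe the complement of a divisor.

\subsection{Thin stratifications}

A \emph{stratification} of $X^{2n}$ is a sequence of compact sets $\emptyset=K^{-1}\subset K^0\subset\dots\subset K^{2n}=X$ such that $K^d\setminus K^{d-1}$ is a $d$--dimensional submanifold, nonempty when $d$ is even. We call its components \emph{$d$--cells}.

\begin{definition}\label{def:model}
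Let $p$ lie in a $2j$--cell $e$. A \emph{local model} at $p$ consists of a closed ball $B$ around $p$ and the following data, depending smoothly on $c\in[0,\frac12]$: a chart $(u,v)\colon B\to\R^{2j}\times\R^{2n-2j}$ centered at $p$, and two primitives $\lambda^c,\mu^c$ of $\omega$ on $B$. We require:
\begin{enumerate}
\item $K^{2j}\cap B=e\cap B=\{v=0\}$, and the pullbacks of $u$ and $\mu^c$ to $e$ do not depend on $c$.
\item The Liouville field $T^c$ of $\mu^c$ is tangent to $e$, and for some $\kappa\in(0,1]$ independent of $c$,
\[
T^c(|u|^2+|v|^2)\geq\kappa c\,(|u|^2+|v|^2).
\]
\end{enumerate}
A Weinstein decomposition is \emph{$\eta$--adapted} at $p$ if $p\in Z_j$ and, for some $c\in(0,\frac12]$, the following hold on $X_j\cap B$:
\[
G_j>0,\qquad |v|<\eta c,\qquad T^cG_l>0\ \text{ wherever }G_l=0\ (l>j),
\]
and $\lambda_j=\lambda^c$ near $X_j\cap B$.
\end{definition}

So near $p$ the sector $Z_j$ is a thin neighborhood of $e$, and an auxiliary Liouville field with a source at $p$ exits through its sides.

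\begin{definition}\label{def:thin}
A stratification is \emph{thin} if $\omega$ has constant rank on each even-dimensional cell $e$, and one can choose
\begin{itemize}
\item an open set of \emph{good points} in each such $e$, meeting every leaf of $\ker(\omega|_e)$, and
\item a local model at each good point,
\end{itemize}
with the following property. Given neighborhoods $O_j$ of $K^{2j}$, finitely many good points, and $\eta>0$, there is a Weinstein decomposition with $X_j\subset O_j$ for all $j$ that is $\eta$--adapted at the given points. If $n\geq1$, its sectors are required to be connected.
\end{definition}

\begin{theorem}\label{thm:thin}
Let $(X^{2n},\omega)$ be closed, and connected if $n\geq1$. If $[\omega]$ is rational, then $X$ has a thin stratification.
\end{theorem}

For $n=0$ this is trivial: take $Z_0=K^0=X$. From now on $n\geq1$, and we assume Theorem~\ref{thm:thin} in dimension $2n-2$.

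\subsection{The complement of a divisor}

We use Giroux's results on Liouville and Weinstein complements in the following form.

\begin{theorem}[\cite{Giroux}]\label{thm:giroux}
After multiplying $\omega$ by a positive constant, there is a Weinstein domain whose boundary is a principal circle bundle $\pi\colon Y\to D$, such that $(X,\omega)$ is obtained from the domain by collapsing the fibers of $\pi$. The contact form $\alpha$ on $Y$ is a connection form with fibers of length one, $D$ is a symplectic submanifold of $X$, and $d\alpha=\pi^*(\omega|_D)$.
\end{theorem}

Rescaling $\omega$ does not affect any of our statements. The form $\omega|_D$ is integral. If $n\geq2$, then $Y$ and $D$ are connected, because $Y$ bounds a connected Weinstein domain. We fix a thin stratification $\{K_D^d\}$ of $D$ and set
\[
M^d=\pi^{-1}(K^d_D)\subset Y .
\]

Let $(W,\lambda)$ be the completion of the domain, with Liouville field $V$ and flow $\phi^t$. The complement of the skeleton is $Y\times\R$, where
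\[
\lambda=\rho\alpha,\qquad\rho=e^s,\qquad V=\partial_s .
\]
We put $\rho=0$ and $s=-\infty$ on the skeleton, and we measure norms with a metric that is $s$--invariant for $s\geq0$. Let $X(R)$ be the result of collapsing the circles in the boundary of $\{\rho\leq R\}$. Thus $X=X(1)$.

We are free to add to $\lambda$ the differential of a compactly supported function. Indeed, let $\tilde\phi^t$ be the new flow, and use it to extend the coordinates $Y\times\R$ inward from infinity. For large $t$, the map $\tilde\phi^{-t}\phi^t$ induces a symplectomorphism from the old $X(1)$ to the new one. By Moser's argument \cite[Section 11.2]{CE}, any compactly supported Weinstein homotopy can be realized by a change of this kind. The next lemma is a standard source of such changes; compare \cite[Chapter 12]{CE}.

\begin{lemma}\label{lem:holonomy}
Suppose that an open $V$--invariant subset of $W$ is the symplectization of a contact manifold $S$, and let $h_t$ be a compactly supported contact isotopy of $S$. There is a function $f$, compactly supported in that subset, such that the Liouville orbit of $\lambda+df$ that begins over $a\in S$ ends over $h_1(a)$.
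\end{lemma}

\begin{proof}
Cut off the homogeneous Hamiltonian of $h_t$ near the negative end. Its time-one map $\Phi$ is the identity near that end and is the lift of $h_1$ near the positive end. By Cartan's formula, $\Phi_*\lambda-\lambda=df$ with $f$ compactly supported.
\end{proof}

We also record a formula. Let $\mu$ be a local primitive of $\omega|_D$ with Liouville field $T$. Write $\alpha=d\theta+\pi^*\mu$, lift $T$ so that $T\theta=0$, and let $\partial_\theta$ be the Reeb field. For any function $A(\rho)$, contracting with $\omega=d\rho\wedge\alpha+\rho\,d\alpha$ shows that
\begin{equation}\label{eq:formula}
-H_{A\theta}=\frac A\rho\,(T-\partial_s)+\frac{dA}{d\rho}\,\theta\,\partial_\theta .
\end{equation}

\section{Putting the complement of the divisor in good position}\label{sec:position}

On $\R^k\times\R^k\times\C^{n-k}$, with coordinates $(x,y,z)$, consider the Liouville form $-y\cdot dx+\lambda_z$, where $\lambda_z$ is the radial primitive. Its Liouville field is $V_\circ=y\partial_y+\frac12z\partial_z$. A vector field $U$ on $\R^k$ gives a function $\widehat U=U(x)\cdot y$, and
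\[
H_{\widehat U}=U\partial_x-(DU^{\mathsf T}y)\,\partial_y .
\]
Fix a smooth function $w$ with $w=0$ on $[0,1]$, $w'>0$ on $(1,2)$, and $w=1$ on $[2,\infty)$. Let $U_\circ=-w(|x|)\,x$.

A \emph{flat $k$--disk} is a disk of zeros $\{|x|\leq1,\ y=z=0\}$ near which $V=V_\circ+H_{\widehat U_\circ}$ in a Darboux chart. Its \emph{core} is the set of points that flow to it. This is an isotropic open $k$--disk. Its \emph{outflow} is the set of points that flow from it. By flowing, the chart extends to a parametrization of the outflow by $\{|x|\leq1\}$, and to a neighborhood of any compact part of $\{|x|\leq1\}$. On the outflow, $x$ is constant along orbits. The \emph{cocore} is the part where $x=0$. When a $k$--disk and a $(k+1)$--disk occur together, we put primes on the coordinates of the second.

\begin{proposition}\label{prop:position}
After adding the differential of a compactly supported function to $\lambda$, the following hold.
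\begin{enumerate}
\item[(a)] The zeros of $V$ form finitely many flat disks, exactly one of dimension $0$. There are compact domains $W_0\subset\dots\subset W_n\subset\{\rho<1\}$, exited by $V$, such that $\Inv(V,W_k\setminus\Int W_{k-1})$ is the union of the $k$--disks and every backward orbit enters $W_n$. We put $W_k=W_n$ for $k>n$.
\item[(b)] The backward orbit of each point of $M^d$ enters $\Int W_{d+1}$.
\item[(c)] The cocores of the $(2j+1)$--disks meet $M^{2j}$ in finitely many points, called \emph{windows}. Each window $p$ lies over a good point of a $2j$--cell. If $\theta$ is defined near $p$ by $\alpha=d\theta+\pi^*\mu^c$ and $\theta(p)=0$, then
\[
|x|^2=|u|^2+\theta^2\quad\text{on $M^{2j}$ near $p$.}
\]
\item[(d)] For odd $k$, finitely many orbits $\gamma$ run from the center of a $k$--disk to a $(k+1)$--disk. For each of them there is a chart $\sigma_\gamma$ on the sphere $\{|x'|=1\}$, centered at the endpoint of $\gamma$, such that $x=\sigma_\gamma(x'/|x'|)$ on the orbits near $\gamma$.
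\item[(e)] If $n\geq2$, every odd-dimensional disk has a window, and every disk of positive even dimension is the end of some $\gamma$.
\end{enumerate}
\end{proposition}

By Definition~\ref{def:model}(1), the identity in (c) does not depend on the parameter $c$.

\begin{proof}
\emph{Step 1: Handles.} We begin with the Weinstein homotopies of \cite[Chapter 12]{CE}, which normalize, reorder, create and cancel critical points. They let us assume that there is a single zero of index $0$, that $V$ is gradient-like for a self-indexing Morse function, and that
\[
V=-x\partial_x+2y\partial_y+\tfrac12z\partial_z
\]
near each zero. Creating a cancelling pair if necessary, we assume that there is a zero of index $2j+1$ whenever there is one of index $2j+2$. Lemma~\ref{lem:holonomy} lets us move the unstable manifolds by any contact isotopy of a regular level set or of $Y$. Such moves preserve the ordering by index.

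Suppose $n\geq2$, so that these contact manifolds are connected. A contact isotopy supported near an arc carries one end of the arc to the other. The derivatives of the contact isotopies fixing a point have two orbits on tangent lines: the lines in the contact hyperplane, and the others. By Sard's theorem, two subspaces of complementary dimensions can therefore be made transverse, unless both lie in the contact hyperplane. The Reeb field is tangent to $M^{2j}\setminus M^{2j-1}$, and a belt sphere of index less than $n$ is not everywhere tangent to the contact hyperplanes. So we can give each attaching sphere of index $2j+2$ a transverse intersection with a belt sphere of index $2j+1$. We can then give each unstable manifold of index $2j+1$ a transverse intersection with $M^{2j}\setminus M^{2j-1}$. These intersections will survive and give (e).

For any $n$, use small isotopies to make attaching and belt spheres of consecutive indices transverse, and to make all unstable manifolds transverse in $Y$ to the preimages of all cells. An unstable manifold of index $k$ has codimension $k$, so it misses $M^d$ when $k>d+1$. The union of those of index at least $k$ is closed. It follows that those of index $2j+1$ meet $M^{2j}$ in a finite set, disjoint from $M^{2j-1}$. These properties are open.

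\emph{Step 2: Moving the windows.} Let $e$ be a $2j$--cell and $M=\pi^{-1}(e)$. Let $\zeta$ be a compactly supported section of the bundle $\ker\alpha\cap\ker(d\alpha|_M)$. The covector $\iota_\zeta d\alpha$ annihilates $TM$, so there is a function $h$ on $Y$ with $h=0$ and $dh=-\iota_\zeta d\alpha$ along $M$. Its contact vector field restricts to $\zeta$ on $M$. Thus a contact isotopy preserving $M^{2j}$ moves a window along the horizontal lift of any path in a leaf of $\ker(\omega|_e)$. Every leaf contains a good point. The leaves have even dimension, so the support can avoid all other windows, as well as $M^{2j-1}$.

Do this for $j=0,1,2,\dots$ in turn, and after each $j$ restore transversality to the higher cells by a small isotopy. The good points form an open set, so in the end all windows lie over good points.

\emph{Step 3: Flattening.} The linear model is invariant under $(x,y)\mapsto(ax,y/a)$. We may therefore assume that $\{|x|\leq2,\ y=z=0\}$ lies as close to the zero as we like. Add to $\lambda$ the differential of
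\[
\chi(|y|^2+|z|^2)\,(1-w(|x|))\,x\cdot y,
\]
where $\chi$ takes values in $[0,1]$, equals $1$ near $0$, and has small support. This creates a flat disk, and it leaves $\{x=0\}$ and $\{y=z=0\}$ invariant. The derivative of $(1-w(|x|))x$ is symmetric with eigenvalues at most $1$. Hence the new field satisfies $V|y|^2\geq2|y|^2$ and $V|z|^2=|z|^2$, and the chart contains no complete orbits other than the points of the disk.

If the supports are small, an orbit that leaves the chart can afterwards meet only supports of higher index. Also, the backward orbits from $M^d$ stay away from the supports of index greater than $d+1$. So the ordering and the intersections arranged above are unchanged.

\emph{Step 4: Matching the charts along $\gamma$.} Fix a $k$--disk with $k$ odd. Let $S$ be the contact manifold of nonconstant orbits in $\{|x|<1\}$, and let $C=\{x=0\}\subset S$. Near $\gamma\in C$, the orbits that end on the $(k+1)$--disk form an isotropic $k$--manifold $\Lambda$ transverse to $C$. We have $z\neq0$ on $\gamma$, because otherwise $-y\cdot dx$ would vanish on $T_\gamma\Lambda$ with $y\neq0$.

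In the slice $|z|=1$, write $\Lambda=\{(x,y(x),z(x))\}$. Choose unitary matrices $A_x$ with $A_xz(x)=z(0)$, and put $\tilde z=A_xz$. The contact form becomes $-\tilde y\cdot dx+\lambda_{\tilde z}$, where $\tilde y-y$ is a function of $(x,z)$. On $\Lambda$ the coordinate $\tilde z$ is constant, so $\tilde y=0$ there. A Darboux chart on the sphere now gives contact coordinates in which the form is
\[
dt-\tilde y\cdot dx+\lambda_{\hat z},\qquad\hat z\in\C^{n-k-1},
\]
and $\Lambda$ is the $x$--plane.

A slice $\{|x'|=\mathrm{const}>1\}$ near the $(k+1)$--disk has coordinates of the same kind. They consist of a chart $\sigma_\gamma$ on the sphere, its dual momenta, $z'$, and $t=\widehat U_\circ$. Choose $\sigma_\gamma$ to agree with $x$ on $\Lambda$. The transition between the two coordinate systems is then a contact germ that fixes $\Lambda$ pointwise.

This germ is isotopic to the identity through such germs. To see this, conjugate by the contact dilations, which have weight two in $t$ and weight one in the other variables. In the limit we obtain the lift of a linear map of the contact hyperplane that multiplies the symplectic form by a positive constant and fixes an isotropic subspace pointwise. These linear maps form a connected group. The contact Hamiltonian of the isotopy vanishes on $\Lambda$, so after it is cut off near $\gamma$ the isotopy still fixes $\Lambda$ pointwise. Lemma~\ref{lem:holonomy} now gives (d), and no new orbits $\gamma$ appear. If the support is small, no orbit through $M^{k-1}$ is affected.

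\emph{Step 5: Normalizing at the windows.} Let $k=2j+1$, and let $p=[0,y,z]\in C$ be a window. By transversality, $(u,\theta)=F(x)$ on $M^{2j}$ for a germ $F$ of a diffeomorphism of $(\R^k,0)$. Compose $F$ with an orthogonal map so that it preserves orientation and, if $z=0$, so that $dF_0^{\mathsf T}$ preserves the ray through $y$. Join $F$ to the identity by germs $F_t$ with the same properties.

The cotangent lifts of the $F_t$ are contact germs that preserve $C$. If $z=0$, they fix $p$. If $z\neq0$, follow them by the time-one maps of Hamiltonians $|z|^2\,\xi_t\cdot x$. These preserve $x$ and translate $y$ on $C$, so for suitable $\xi_t\in\R^k$ the composite fixes $p$. In both cases the isotopy is generated by Hamiltonians that vanish on $C$, so it still preserves $C$ after being cut off near $p$. Lemma~\ref{lem:holonomy}, applied to the inverse isotopy, replaces $x$ by $F(x)$ near the window and creates no new windows. This gives (c).

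Every bounded nonconstant orbit still runs from a disk to a disk of higher dimension. For the $W_k$, take sublevel sets of a Lyapunov function and push them into $\{\rho<1\}$ by the flow. This gives (a) and (b).
\end{proof}

\section{Splitting off the sectors}\label{sec:split}

We now cut the sectors out of $W$ in the order $Z_n,\dots,Z_1$. Let $k=2j+1$. The sector $Z_{j+1}$ will have three kinds of parts:
\begin{enumerate}
\item a ball $\{|x'|\leq\frac12\}$ around the cocore of each $(k+1)$--disk;
\item a slab $\{|x|\leq r\}$ around the cocore of each $k$--disk;
\item the region over the $j$th sector of $D$, above a large height $s=L$.
\end{enumerate}
The balls and slabs will contribute $0$--handles. Each orbit $\gamma$ will contribute a $1$--handle from a slab to a ball, and each window a $1$--handle from a slab to the third part.

\subsection{Choosing the decomposition of the divisor}

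Near a window $p$ we have the function $\theta$ associated with $\mu^c$. In the same way, define $\vartheta$ by $\alpha=d\vartheta+\pi^*\lambda^c$ and $\vartheta(p)=0$. Put
\[
q=|u|^2+|v|^2+\vartheta^2 .
\]
Fix $q_0>0$ so small that, for all values of the parameters $c$, the sets $\{q\leq3q_0\}$ around the windows are disjoint compact balls on which $x$ is defined and Proposition~\ref{prop:position}(c) holds.

\begin{lemma}\label{lem:constants}
For every sufficiently small $r\in(0,\frac13)$ there are $\eta>0$ and compact, circle-invariant neighborhoods $N_0\subset\dots\subset N_{n-1}=Y$ of the sets $M^{2j}$ such that:
\begin{enumerate}
\item every backward orbit from $N_j$ enters $\Int W_{2j+1}$;
\item the sets $\{|x|\leq2r\}$ of the $(2j+1)$--disks meet $N_j$ only inside the sets $\{q<q_0\}$ around their windows;
\item $(T^c+2\theta\partial_\theta)|x|^2>0$ at all points where $q\leq q_0$, $|x|=r$ and $|v|<\eta c$.
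\end{enumerate}
These statements remain true if $\eta$ and the $N_j$ are made smaller.
\end{lemma}

\begin{proof}
Parts (1) and (2) follow from Proposition~\ref{prop:position}(b),(c) and compactness. The field $T^c+2\theta\partial_\theta$ is tangent to $\{v=0\}$, where $|x|^2=|u|^2+\theta^2$. Hence the function
\[
(T^c+2\theta\partial_\theta)|x|^2-\kappa c|x|^2
\]
is nonnegative on $\{v=0\}$. It is smooth in the point and in $c$, so it is at least $-C_0|v|$ for a constant $C_0>0$. Take $\eta<\kappa r^2/C_0$ at every window.
\end{proof}

Fix such an $r$. We take it so small that, on the cores of the $(k+1)$--disks, the sets $\{|x|\leq3r\}$ and $\{|\sigma_\gamma|\leq3r\}$ lie in the neighborhoods of Proposition~\ref{prop:position}(d).

Only now do we choose a Weinstein decomposition of $D$. Denote its functions by $g_j$, its sectors by $Z^D_j$, its forms and fields by $\lambda^D_j$ and $V^D_j$, and put $D_j=\{g_l\leq0\text{ for }l>j\}$. We choose it so that $\pi^{-1}(D_j)\subset\Int N_j$ and so that it is $\eta$--adapted at the projection of each window. This fixes a value of $c$ at each window, and we write $T=T^c$.

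Choose $\tau_0\in(0,1)$ so small that all of these properties persist when the $g_l$ are replaced by $g_l-\tau$, for $0\leq\tau\leq\tau_0$. We also require that the derivatives $V^D_jg_l$ and $Tg_l$ exceed $\tau_0$ wherever they are required to be positive. Put
\[
\tau(s)=\tau_0/s,\qquad E_j=\{s\geq1,\ g_l\leq\tau(s)\text{ for all }l>j\}\subset N_j\times\R .
\]
The purpose of $\tau(s)$ is to make $\partial_s$ transverse to the sides of $E_j$:
\begin{equation}\label{eq:tilt}
\partial_s(g_l-\tau)=\tau_0/s^2 .
\end{equation}
Since $g_0=1$, we have $E_{-1}=\emptyset$. We also put $N_{-1}=W_{-1}=\emptyset$.

\subsection{Splitting off one sector}

For the rest of this section, the functions $G_l$ and the sets $X_j$ and $Z_j$ are on $W$.

\begin{definition}\label{def:admissible}
Let $\nu_j$ differ from $\lambda$ by the differential of a compactly supported function, and let $V^-_j$ be its Liouville field. The pair $(X_j,\nu_j)$ is \emph{admissible} if:
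\begin{enumerate}
\item $X_j$ agrees with $E_{j-1}$ for large $s$;
\item $V^-_j$ exits $X_j$, the set $W_{2j}$ lies in $\Int X_j$, and every backward orbit of $V^-_j$ in $X_j$ enters $W_{2j}$;
\item $\nu_j=\lambda$ near $W_{2j}\cup(N_{j-1}\times\R)$.
\end{enumerate}
\end{definition}

The pair $(X_n,\nu_n)=(W,\lambda)$ is admissible. Condition (2) implies that every compact invariant subset of $X_j$ lies in $W_{2j}$.

\begin{proposition}\label{prop:split}
Let $0\leq j<n$, and let $(X_{j+1},\nu_{j+1})$ be admissible. For every sufficiently large $L$ there are a piecewise smooth function $G_{j+1}$ and a form $\nu_j$ such that:
\begin{enumerate}
\item $(X_j,\nu_j)$ is admissible;
\item $V^-_j-V^-_{j+1}$ is supported in $\{s\leq L+2\}$ and has $C^1$--norm $O(L^{-3})$;
\item for all sufficiently large $R$, the image in $X(R)$ of $Z_{j+1}\cap\{\rho\leq R\}$ satisfies the two conditions of Definition~\ref{def:WD}. If $n\geq2$, it is connected.
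\end{enumerate}
\end{proposition}

\begin{proof}
Put $k=2j+1$. Fix $s_0\geq1$ such that $X_{j+1}=E_j$ and $\nu_{j+1}=\lambda$ for $s\geq s_0$. Fix a nonincreasing function $\beta$ with $\beta=1$ on $(-\infty,0]$ and $\beta=0$ on $[1,\infty)$. Implied constants may depend on all earlier choices, but not on $L$ or $R$.

\emph{Step 1: The balls and slabs.} Extend the charts of the $k$-- and $(k+1)$--disks by the flow of $V^-_{j+1}$. By Definition~\ref{def:admissible}(3), they agree with the previous charts on $W_{k+1}$ and on $N_j\times\R$.

By Lemma~\ref{lem:constants}(1), the outflow of a $(k+1)$--disk misses $X_{j+1}\cap\{s\geq s_0\}$. Each of its nonconstant orbits leaves $W_{k+1}$, and hence leaves $X_{j+1}$. So the outflow meets $X_{j+1}$ in a compact part of the chart. For small $\delta_0>0$, the chart therefore covers a compact set $X_{j+1}\cap\{|x'|\leq1+3\delta_0\}$.

Consider a point of this set with $|x'|>1$. Along its backward orbit $x'/|x'|$ is constant. If $\delta_0$ is small, the orbit comes very close to the core before it moves away from the disk. By Proposition~\ref{prop:position}(d), in this region the sets $\{|x|\leq2r\}$ of the $k$--disks are exactly the cones $\{|\sigma_\gamma|\leq2r\}$, and $x=\sigma_\gamma$ near them. We extend $x$ over the parts of these cones where $\frac14\leq|x'|\leq1$ by the same formula. Define the closed set
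\[
Q=X_{j+1}\cap\big(\{|x|\leq r\}\cup\{|x'|\leq\tfrac12\}\big),
\]
where the union is over all $k$-- and $(k+1)$--disks. The field $V^-_{j+1}$ is tangent to the walls $\{|x|=r\}$ and $\{|x'|=\frac12\}$. We call the compact set $X_{j+1}\cap\{|x'|\leq\frac14\}$ the \emph{hub} of the $(k+1)$--disk.

\emph{Step 2: A Hamiltonian transverse to the walls.} Let $b_0=\beta(2|x|/r-3)$. This equals $1$ for $|x|\leq\frac32r$ and $0$ for $|x|\geq2r$. We add three functions.

The first is $b_0\,x\cdot y$ in the charts of the $k$--disks. On the cones, the function $\widehat U$ for the angular field $U=\sigma_\gamma\partial_{\sigma_\gamma}$ has the same Poisson brackets with $x$ as $x\cdot y$ does. Using cutoff functions of $|x'|$, we pass from $x\cdot y$ to this $\widehat U$ in $1+2\delta_0\leq|x'|\leq1+3\delta_0$, and from $\widehat U$ to $0$ in $\frac14\leq|x'|\leq\frac13$. These cutoff functions Poisson commute with $x$.

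The second is $(1-b_0)\,x\cdot y$, cut off outside a small neighborhood of the $k$--disks. The third is $x'\cdot y'$, multiplied by a cutoff function of $|x'|$ that drops from $1$ to $0$ on $[1+\delta_0,1+2\delta_0]$.

Let $I$ be the sum, cut off outside a small neighborhood of $X_{j+1}$ by a function that is independent of $s$ for large $s$. Near $X_{j+1}$ it has the following properties.
\begin{enumerate}
\item[(I1)] $H_I|x|^2>0$ on $\{|x|=r\}$, and $H_I|x'|^2>0$ on $\{|x'|=\frac12\}$.
\item[(I2)] Near each $k$-- or $(k+1)$--disk, $I=\widehat U_1$. For a $k$--disk, $U_1=x$. For a $(k+1)$--disk, $U_1$ is $x'$ plus an angular field, which vanishes for $|x'|\leq\frac14$ and equals $\sigma_\gamma\partial_{\sigma_\gamma}$ where $|\sigma_\gamma|\leq r$ and $|x'|\geq\frac13$. On each hub, $I=x'\cdot y'$.
\end{enumerate}
For large $s$ the function $I$ is homogeneous, so $H_I$ is $s$--invariant. The closed set $W_{2j}\cup(N_{j-1}\times\R)$ misses the outflows of the $k$-- and $(k+1)$--disks, and the hubs from earlier stages miss $X_{j+1}$. We may therefore assume that the support of $I$ misses all of these sets.

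\emph{Step 3: The sector.} Choose $\psi\colon Y\to[0,1]$ as follows. Near each window of a $k$--disk, it is a nondecreasing function of $q$ that vanishes for $q\leq q_0$ and equals $1$ for $q\geq2q_0$. Elsewhere it equals $1$. Near $\pi^{-1}(Z^D_j)$ we write $d\vartheta$ for the closed form $\alpha-\pi^*\lambda^D_j$, and we lift $V^D_j$ to its kernel. By adaptedness, this agrees with the notation at the windows. Choose $\delta\in(0,1)$ with $\delta|V^D_j\psi|<1$. Define
\[
Z_{j+1}=Q\cup\big(X_{j+1}\cap\{s\geq L+\delta\psi,\ g_j\geq\tau(s)\}\big).
\]
Near its zero set, the corresponding function is
\[
G_{j+1}=\max\big\{r^2-|x|^2,\ \tfrac14-|x'|^2,\ \min\{s-L-\delta\psi,\ g_j-\tau\}\big\}.
\]
By Lemma~\ref{lem:constants}(2) and adaptedness, on $Q\cap\{s\geq s_0\}$ we have $q<q_0$, $|v|<\eta c$ and $g_j>\tau$. In particular, $\{|x|=r\}$ is a wall of $Z_{j+1}$ only for $s\leq L$. We call $\{s=L+\delta\psi\}$ the \emph{floor}, and we call the walls of $X_{j+1}$ the \emph{old walls}.

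\emph{Step 4: The remainder is admissible.} Put $\eps=L^{-3}$ and
\[
\nu_j=\nu_{j+1}-\eps\,d\big(\beta(s-L-1)\,I\big).
\]
Conclusion (2) and conditions (1) and (3) of Definition~\ref{def:admissible} are immediate.

The field $V^-_j$ exits $X_j$ through the walls of $Q$ by (I1), and through the floor because $\partial_s$ does. It exits through the old walls in $\{s\leq s_0\}$ by compactness. On the walls $\{g_l=\tau\}$ with $l\geq j$, the margin \eqref{eq:tilt} is at least $\tau_0/(L+2)^2$ on the support of the perturbation, and this dominates $O(L^{-3})$.

For large $L$, backward orbits in $X_j$ still enter $W_{k+1}$. By Lemma~\ref{lem:dynamics}(1), the invariant sets in the two layers $W_{k+1}\setminus\Int W_k$ and $W_k\setminus\Int W_{k-1}$ lie near the flat disks. There the field is $V_\circ+H_{\widehat U}$ with $U=U_\circ-\eps U_1$. Since $DU_\circ$ is symmetric and nonpositive, $|y|^2+|z|^2$ increases strictly unless it is zero. On $\{y=z=0\}$, the radial component of $U$ is strictly negative away from the center. The centers are not in $X_j$. Thus neither layer contains an invariant subset of $X_j$, and all backward orbits in $X_j$ enter $W_{2j}$. This proves (1).

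\emph{Step 5: A Liouville form on the sector.} Let
\[
a(s)=2e^{s-L}\,\big(1-\beta(s-s_0)\big)\,\beta(s-L-1)
\]
and
\[
\nu^+=\nu_{j+1}+\eps\,d\big(\beta(s-L+3)\,I\big)-\sum_{p}d\big(a(s)\,\rho\,\theta\,\beta(q/q_0-2)\big),
\]
where $p$ runs over the windows of the $k$--disks. Let $V^+$ be its Liouville field. On $\{s\leq s_0+1\}$ the last term contributes $O(e^{-L})$. Where $q\leq2q_0$ and $s_0+1\leq s\leq L+1$, formula \eqref{eq:formula} gives
\begin{equation}\label{eq:channel}
V^+=(1-a)\,\partial_s+a\,(T+2\theta\partial_\theta)+O(\eps).
\end{equation}
The error term is $\eps H_I$ for $s\leq L-3$, and it is zero for $s\geq L-2$.

Let $b(s)$ be nondecreasing, zero for $s\leq L$, positive for $s>L$, and equal to $1$ for $s\geq L+\delta/2$. Near $Z_{j+1}$, define
\[
\lambda_{j+1}=\nu^+-R\,d(b\vartheta).
\]
This makes sense because the part of $Z_{j+1}$ with $L\leq s\leq L+\delta/2$ lies near the windows, where $\vartheta$ is a function. By \eqref{eq:formula}, the Liouville field is
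\[
V_{j+1}=V^++R\,\Xi,\qquad\rho\,\Xi=b\,(V^D_j-\partial_s)+b'\vartheta\,\partial_\theta .
\]
For $s\geq L+2$ we have
\begin{equation}\label{eq:top}
\lambda_{j+1}=(\rho-R)\alpha+R\,\pi^*\lambda^D_j,\qquad V_{j+1}=\Big(1-\frac R\rho\Big)\partial_s+\frac R\rho\,V^D_j .
\end{equation}
This form extends smoothly over $D\subset X(R)$. The field is tangent to $D$, restricts to $V^D_j$ there, and is repelling in the normal directions.

\emph{Step 6: The field exits the sector.} First suppose $s\leq L$, so that $V_{j+1}=V^+$. On $\{s\leq s_0+1\}$ the field exits through the old walls by compactness. It exits through the walls of $Q$ there by (I1), since $e^{-L}\ll\eps$.

For $s_0+1\leq s\leq L$ we use \eqref{eq:channel}. On an old wall,
\[
V^+(g_l-\tau)=\frac{\tau_0}{s^2}+a\Big(Tg_l-\frac{\tau_0}{s^2}\Big)+O(\eps)>0 .
\]
On $\{|x|=r\}$, the function $(T+2\theta\partial_\theta)|x|^2$ has a positive lower bound, by Lemma~\ref{lem:constants}(3) and compactness. For $s\leq L-3$ the error term also increases $|x|^2$. For $s\geq L-3$ it is negligible, because $a\geq2e^{-3}$. On the part of the floor where $s=L$, we have $d\psi=0$ and $V^+s=-1$.

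Now suppose $s>L$, so that $b>0$. On the floor,
\[
\rho\,\Xi(s-\delta\psi)=-b\,(1+\delta V^D_j\psi)-\delta\,b'\,\vartheta\,\partial_\theta\psi<0,
\]
because $\vartheta\,\partial_\theta\psi\geq0$. On a wall $\{g_l=\tau\}$,
\[
\rho\,\Xi(g_l-\tau)=b\,(V^D_jg_l-\tau_0/s^2),
\]
which is positive for $l>j$ and negative for $l=j$.

So on the compact part of the boundary where $s\leq L+2$, the field $\Xi$ exits wherever $s>L$ and vanishes elsewhere, while $V^+$ exits on a neighborhood of $\{s\leq L\}$. Hence $V^++R\,\Xi$ exits there for all large $R$. For $s\geq L+2$, formula \eqref{eq:top} gives
\[
V_{j+1}(g_l-\tau)=\frac R\rho\,V^D_jg_l-\Big(\frac R\rho-1\Big)\frac{\tau_0}{s^2},
\]
which has the sign of $V^D_jg_l$ whenever $\rho\leq R$.

\emph{Step 7: The dynamics in the sector.} For large $L$ and $R$, on $Z_{j+1}$ we have $V_{j+1}s>0$ when $s_0\leq s\leq L-2$, and $V_{j+1}s<0$ when $s\geq L$ and $\rho<R$. As in Step 4, the limit sets in $\{s\leq s_0\}$ lie near the flat disks and in $\{y=z=0\}$, where the field is now $U_\circ+\eps U_1$. The limit sets in the sector are therefore the following.
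\begin{itemize}
\item In a $k$--disk, the field on $\{|x|\leq r\}$ is $\eps x$. This gives one zero of index $0$.
\item Near a $(k+1)$--disk, the radial component is $(\eps-w(|x'|))\,x'$, and the angular component repels from the axis of each cone. This gives one zero of index $0$ at the center, and one zero of index $1$ on each axis, where $w(|x'|)=\eps$. The only other complete orbits there are the segments joining them.
\item In $\{L-2\leq s\leq L\}$, near a window $p$, the field is exactly $(1-a)\partial_s+a(T+2\theta\partial_\theta)$. The function $|u|^2+|v|^2+\theta^2$ increases strictly unless it is zero. This gives one zero of index $1$, over $p$, where $a=1$.
\item In $D$ we have the zeros of $V^D_j$, with their indices unchanged.
\end{itemize}
All of these zeros are hyperbolic. Orbits cross $\partial W_k$, $\partial W_{k+1}$, $\{s=L-2\}$ and $\{s=L\}$ in one direction only, and $V^D_j$ has no cycles. So there are no cycles, and Lemma~\ref{lem:dynamics}(2) applies.

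Finally, let $n\geq2$. Each point of the sector flows backward to a zero. Each $\gamma$, continued along the axis of its cone, joins the centers of two disks inside the sector. The orbit of $V$ through a window joins the center of a $k$--disk to $Z^D_j$ inside the sector. By Proposition~\ref{prop:position}(e) and the connectedness of $Z^D_j$, the sector is connected.
\end{proof}

\section{Compressing the sectors}\label{sec:compress}

Apply Proposition~\ref{prop:split} for $j=n-1,\dots,0$, each time taking $L$ large compared with all earlier choices. Write $V^-=V^-_0$, and let $\phi_-^t$ be its flow. The last remainder $Z_0=X_0$ is compact, $V^-$ exits it, and all of its backward orbits converge to the single source in $W_0$. So $Z_0$ is a Weinstein ball with $\lambda_0=\nu_0$. If $n=1$, its complement $Z_1$ is automatically connected.

We thus have a Weinstein decomposition of $X(R)$ with connected sectors, for every large $R$. To close the induction, we must carry it to $X$ in such a way that it becomes thin.

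\subsection{The stratification and its local models}

Let $\Sk_d=\bigcap_t\phi^{-t}(W_d)$ be the union of the cores of the disks of dimension at most $d$. Define $K^d\subset X$ to be the union of $\Sk_d$ and the image of $M^{d-2}\times\{s\leq0\}$, where $M^{d-2}$ is empty for $d<2$. By Proposition~\ref{prop:position}(b), the second set accumulates on the skeleton only inside $\Sk_{d-1}$. Hence the $K^d$ form a stratification. Its $d$--cells are the cores of the $d$--disks and the open disk bundles over the $(d-2)$--cells of $D$.

A core is isotropic. On the core of an even-dimensional disk, the good points are those with $|x'|<\frac18$. At $p=(x_0,0,0)$ take a small ball $B\subset\{|x'|<\frac18\}$ in the chart, and put
\[
u=x'-x_0,\quad v=(y',z'),\quad\lambda^c=\lambda+c\,d(x'\cdot y'),\quad\mu^c=\lambda+c\,d(u\cdot y').
\]
Then $T^c=c\,u\partial_u+(1-c)y'\partial_{y'}+\frac12z'\partial_{z'}$, so this is a local model.

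On the disk bundle over an even-dimensional cell $e$ of $D$, the kernel of $\omega$ is the horizontal lift of $\ker(\omega|_e)$. So the rank is constant, and we declare all points over good points to be good. Let $p$ be such a point, with $\rho(p)=\rho_0$. Let $(u_D,v_D,\lambda^c_D,\mu^c_D)$ be the model below it, and write $\alpha=d\theta+\pi^*\mu^c_D$. Put
\[
v=v_D,\qquad\lambda^c=(\rho-1)\alpha+\pi^*\lambda^c_D,\qquad\mu^c=\rho\alpha-d(A\theta).
\]
If $\rho_0<1$, take $\theta(p)=0$, $A=\frac12(\rho+\rho_0)$, and $u=(u_D,\rho-\rho_0,\theta)$. If $\rho_0=1$, let $\theta$ vanish at a fixed point of the fiber, and take $A=1$ and $u=(u_D,\sqrt{1-\rho}\,e^{-2\pi i\theta})$. By \eqref{eq:formula}, in both cases $T^c$ is the sum of $(A/\rho)T^c_D$ and half the radial field of the two new coordinates. Since $A/\rho\geq\frac12$, this is a local model on a small ball $B$.

The stratification and these models depend only on the stratification and models of $D$ and on Proposition~\ref{prop:position}. They do not depend on the choices made in Section~\ref{sec:split}.

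\subsection{Thinness}

\begin{proposition}\label{prop:compress}
The stratification $\{K^d\}$ is thin.
\end{proposition}

\begin{proof}
Suppose we are given neighborhoods $O_j$, finitely many good points, and $\eta>0$. Choose $t_1$ so large, and the $N_j$ so small, that the sets
\[
\Omega_j=\phi^{-t_1}(W_{2j})\cup(N_{j-1}\times\R)
\]
satisfy $\Omega_j\cap\{\rho\leq1\}\subset O_j$. This is possible because $M^{2j-2}$ flows backward into $\Int\phi^{-t_1}(W_{2j-1})$ in bounded time. Define $\Omega_j'\subset\Omega_j$ in the same way, with $W_{2j-1}$ in place of $W_{2j}$. Both sets are preserved by the backward flow of $V$.

Carry out Section~\ref{sec:split} with a decomposition of $D$ that is also $\eta$--adapted below the given points in the disk bundles. The estimates in Step 4 of Proposition~\ref{prop:split} apply to each later perturbation as well. So we may assume that $V^-$ exits every $X_j$ and that its backward orbits in $X_j$ enter $W_{2j}$. Fix $s_*$ larger than all the numbers $L+2$.

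\emph{The limit of $X_j$.} As $t\to\infty$, the closed sets $\phi_-^{-t}(X_j)$ decrease to $\Inv(V^-,X_j)$. We locate this set when all the numbers $L$ are large. Its bounded orbits lie in $W_{2j}$, hence in $\Int\phi^{-t_1}(W_{2j})$ by Lemma~\ref{lem:dynamics}(1).

An unbounded orbit is vertical for $s\geq s_*$, and there it lies over $\pi^{-1}(D_{j-1})\subset\Int N_{j-1}$. Follow it backward to $s=0$. By Proposition~\ref{prop:split}(2), each stage moves it in $Y$ by only $O(L^{-2})$. It then stays close to an orbit of $V$ for a bounded time, until it enters $\Int\phi^{-t_1}(W_{2j-1})$, where it remains. So the unbounded orbits lie in $\Int\Omega'_j$.

We have $X_j\cap\{s\geq s_*\}\subset\Omega_j$, and $\{s\leq s_*\}$ is compact. Therefore $\phi_-^{-t}(X_j)\subset\Omega_j$ for large $t$.

\emph{The identification with $X$.} Fix $t_0>s_*$ so large that $\phi^{t_0}(B)\subset\{s>s_*\}$ for the balls $B$ at the given points in the disk bundles. For large $t$, put
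\[
\Psi=\phi^{-t_0}\circ\phi_-^{-t},\qquad R=e^{t_0+t}.
\]
Then $\Psi^*\omega=\omega/R$, and $\Psi$ is the map $\rho\mapsto\rho/R$ near $\{\rho=R\}$. It induces a diffeomorphism $X(R)\to X$. The sets $\Psi(Z_j)$, with the forms $R^{-1}\Psi_*\lambda_j$, are a Weinstein decomposition of $X$, and $\Psi(X_j)\subset O_j$. It remains to check adaptedness.

\emph{Points in the disk bundles.} Let $p$ lie over a $2j$--cell of $D$. On $B$, the map $\Psi^{-1}$ is $\rho\mapsto R\rho$. The walls are $\{g_l=\tau(s)\}$ with $s=\log(R\rho)$, and the Liouville form is $\lambda^c$ by \eqref{eq:top}. On a wall with $l>j$,
\[
T^c(g_l-\tau)=\frac A\rho\Big(T^c_Dg_l-\frac{\tau_0}{s^2}\Big)+\frac{\tau_0}{s^2}>0 .
\]
The other conditions are inherited directly from $D$.

\emph{Points in the cores.} At the source, $\Psi(Z_0)$ is an arbitrarily small neighborhood with Liouville form $\lambda$, so we can take $c=\frac12$.

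Now let $p=(x_0,0,0)$ lie in a $2j$--disk with $j\geq1$. Let $\eps$ be the constant used to construct $Z_j$, and take $c=\eps$. On the hub of this disk,
\[
V^-=V_\circ-\eps H_{x'\cdot y'},\qquad V_j=V_\circ+\eps H_{x'\cdot y'} .
\]
The compact set $\phi^{t_0}(B)$ lies in the $V$--outflow of the disk, so it misses $\Omega'_j$. It can therefore meet $\Inv(V^-,X_j)$ only inside $W_{2j}$, and so only in the hub. A point of the hub with $v\neq0$ flows out of $X_j$. Hence, for large $t$, the function $|v|$ is as small as we like on $\Psi(X_j)\cap B$. In particular it is less than $\eta c$.

When $|v|$ is small enough, $\phi^{t_0}$ takes a point of $\Psi(X_j)\cap B$ into the hub. Its forward $V^-$--orbit stays in $X_j$ for time $t$, so it stays in the hub. Thus, near $\Psi(X_j)\cap B$,
\[
\Psi^{-1}(x',y',z')=\big(e^{-\eps t}x',\ Re^{\eps t}y',\ R^{1/2}z'\big).
\]
On the hub we have $G_j>0$. The formula shows that $R^{-1}\Psi_*\lambda_j=\lambda^c$, and $p\in\Psi(Z_j)$ because $\Psi^{-1}(p)=(e^{-\eps t}x_0,0,0)$. The field $T^c$ pulls back to
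\[
V_\circ+\eps H_{(x'-e^{-\eps t}x_0)\cdot y'} .
\]
On the compact hub this converges to $V_j$ as $t\to\infty$. So for large $t$ it exits through the walls $\{G_l=0\}$ with $l>j$.

Finally, mollify the functions $G_j\circ\Psi^{-1}$. All of the conditions that we have verified are preserved.
\end{proof}

We can now deduce the results stated in the introduction.

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:thin-intro} and \ref{thm:thin}]
Theorem~\ref{thm:thin} holds for $n=0$, and Proposition~\ref{prop:compress} is the inductive step. By Definition~\ref{def:thin}, we obtain a Weinstein decomposition with connected sectors and with $X_j$ inside any given neighborhood of $K^{2j}$. Put the zero sets of the $G_j$ in general position. The sectors are then manifolds with corners whose interiors are disjoint. The sector $Z_0$ is connected and has only zeros of index $0$, so it is a ball.
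\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Projective spaces}
For $X=\CP^n$ we can take $D=\CP^{n-1}$, whose complement is a ball. There are no flat disks of positive dimension and no windows. Each $Z_{j+1}$ has the same zeros as $Z^D_j$, so by induction all $n+1$ sectors are balls. The sets $K^{2j}$ form a flag of linear subspaces.

\subsection{Four-manifolds}
Let $n=2$ and let $D$ have genus $g$. The decomposition of $D$ consists of a disk and its complement. The sector $Z_2$ is a disk bundle over the complement, so it is $\natural^{2g}(S^1\times B^3)$. The sector $Z_1$ is a neighborhood of one fiber together with the cocores of all $1$-- and $2$--handles of $X\setminus D$. Its own $1$--handles correspond to the points where the belt spheres of the $1$--handles meet the attaching circles of the $2$--handles or the boundary of the fiber. With Remark~\ref{rmk:trisection}, this produces Weinstein trisections without the use of branched coverings.

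\subsection{Tori}
For any rational symplectic form on $T^{2n}$, Theorem~\ref{thm:main} gives one ball and $n$ further Weinstein $1$--handlebodies. By Proposition~\ref{prop:sharp}, each of these $n$ sectors must contain a $1$--handle. So in every dimension, neither the number of sectors nor the number of balls in Theorem~\ref{thm:main} can be improved.

\end{document}
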